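\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\g}{\mathfrak g}
\newcommand{\cc}{\mathbf c}
\newcommand{\ind}{\mathbf 1}
\newcommand{\HF}{\mathsf{HF}}
\newcommand{\tim}{\mathsf t}
\newcommand{\yy}{\mathsf y}
\newcommand{\sg}{\mathsf s}
\newcommand{\ee}{\mathrm e_1}
\newcommand{\calK}{\mathcal K}
\newcommand{\calI}{\mathcal I}
\newcommand{\calY}{\mathcal Y}
\DeclareMathOperator{\Cov}{Cov}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Two-point function at the discontinuous Potts transition]
{The two-point function of the 2D Potts model\\ at its discontinuous transition}
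\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the $q$-state Potts model on the square lattice, $q>4$, at its
transition temperature, where one disordered and $q$ ordered phases coexist.
We prove that in each of these phases the truncated spin--spin correlation is
of order $|x|^{-2}e^{-2\nu(x)}$, up to multiplicative constants and uniformly
in the direction of $x$, with one and the same norm $\nu$. Thus the
Ornstein--Zernike law, whose prefactor is $|x|^{-1/2}$, fails at the
transition, and the ordered and disordered correlation lengths are equal. The
results hold for FK percolation with any real $q>4$.

The proof passes through the six-vertex model to the Ashkin--Teller
random-cluster model, in which Dober, Glazman and Ott described one long
cluster as a random walk. We turn a long FK loop into two non-crossing
clusters of that model and estimate their repulsion using only the FKG
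inequality. The ordered phase is reached by comparing the free and the wired
representations of a single height function.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and results}

The Potts model gives one of $q$ colours to each vertex of a graph and favours
agreement between neighbours, the more strongly the lower the temperature $T$.
On $\Z^2$ it is ordered below $T_c(q)=1/\ln(1+\sqrt q)$ and disordered above
it~\cite{BD12}. This article concerns the decay of correlations exactly at
$T_c(q)$, for $q>4$.

\subsubsection*{The transition point}
Much is now known about this regime:
\begin{itemize}
\item the transition is discontinuous, and correlations in the disordered
phase decay exponentially, at the rate predicted in~\cite{KSZ89,BW93};
see~\cite{DGHMT21};
\item there are $q+1$ pure phases, one disordered and $q$ ordered~\cite{GM23};
\item the order--disorder interface converges to a Brownian
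bridge~\cite{DGO25}, and the order--order interface splits into two
non-intersecting ones~\cite{DGO26};
\item Baxter's formulas have recently been proved~\cite{Bax26}, and the Wulff
crystal becomes round as $q\downarrow4$~\cite{MM26}.
\end{itemize}
To our knowledge, two basic questions on the two-point function have remained
open. The first is the correction to its exponential decay. The second is the
rate of decay in the ordered phases. Janke and Kappler~\cite{JK95} conjectured
from simulations that the ordered and disordered correlation lengths are
equal, whereas earlier heuristics had suggested a ratio of $1/2$. We answer
both questions.

\subsubsection*{The Ornstein--Zernike law and its failure}
For $T>T_c$, a long cluster behaves like a directed random walk, and the
exponential decay has the Ornstein--Zernike prefactor
$|x|^{-1/2}$~\cite{CIV08}. That theory needs exponential decay under wired
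boundary conditions, which fails at $T_c$. Duminil-Copin and Tassion list the
validity of the law at a discontinuous transition as an open
question~\cite[Section~1.4]{DT20}.

A different prefactor, $|x|^{-2}$, arises when correlations are carried by two
walks that avoid each other. This happens in the planar Ising model at low
temperature~\cite{Wu66,BF85} and for finite connections in supercritical
planar Bernoulli percolation~\cite{CIL10}; see also~\cite{DA24} on
non-intersecting subcritical FK clusters. At $T_c$, the two walks are the two
sides of a long bubble of one phase inside the other.

\subsection{Potts model}
For a Gibbs measure $\mu$ of the Potts model on $\Z^2$, the truncated
two-point function is
\[
 \mathsf K_\mu(x):=\sum_{i=1}^q\Cov_\mu\big(\ind_{\sigma_0=i},\ind_{\sigma_x=i}\big).
\]
Let $\nu$ be the inverse correlation length of the Ashkin--Teller model
associated with $q$. It is a norm on $\R^2$, defined in
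Section~\ref{sec:atrc}. Set
\[
 \g(x):=(1+|x|)^{-2}\,e^{-2\nu(x)}.
\]

\begin{theorem}\label{thm:potts}
Let $q>4$ be an integer and $T=T_c(q)$. There exist $c,C>0$ such that, for
each of the $q+1$ pure phases $\mu$ and every $x\in\Z^2$,
\[
 c\,\g(x)\le \mathsf K_\mu(x)\le C\,\g(x).
\]
\end{theorem}

\begin{remark}
The estimate is up to constants. We do not prove that
$\mathsf K_\mu(x)/\g(x)$ converges along a fixed direction.
\end{remark}

\subsection{FK percolation}
Let $\phi^0$ and $\phi^1$ be the free and wired FK measures on $\Z^2$ with
cluster weight $q$ and edge weight $p_c=\sqrt q/(1+\sqrt q)$;
see~\cite{Gri06}. Put $\theta:=\phi^1(0\leftrightarrow\infty)$.

\begin{theorem}\label{thm:fk}
Let $q>4$ be real. Uniformly in $x\in\Z^2$,
\[
 \phi^0(0\leftrightarrow x)\asymp\g(x)
 \qquad\text{and}\qquad
 \phi^1(0\leftrightarrow x)-\theta^2\asymp\g(x).
\]
\end{theorem}

By the Edwards--Sokal coupling, $\frac q{q-1}\mathsf K_\mu(x)$ equals the
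first of these quantities in the disordered phase and the second in an ordered
phase. Theorem~\ref{thm:potts} is therefore a special case.

\subsection{Six-vertex model}
No local observable of FK percolation has slower decay. This follows from a
bound for the height function $h$ of the six-vertex model with weights
$(1,1,\cc)$, where $\cc=\sqrt{2+\sqrt q}>2$, in the flat state $\HF$ defined
in Section~\ref{sec:couplings}.

\begin{theorem}\label{thm:local}
Let $q>4$. For all sites $y,z$,
\[
 0\le\Cov_{\HF}(h(y),h(z))\le C\,\g(z-y).
\]
If $F$ and $G$ depend on finitely many edges and $G_x$ is the translate of $G$
by $x\in\Z^2$, then $|\Cov(F,G_x)|\le C_{F,G}\,\g(x)$ under $\phi^0$ and under
$\phi^1$.
\end{theorem}

\subsection{Summary: what is new?}
We take from Dober, Glazman and Ott~\cite{DGO25} the idea of studying the
transition through the Ashkin--Teller random-cluster (ATRC) model
of~\cite{PV97}. That model has a unique Gibbs measure and mixes well, and a
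single long cluster in it has a renewal structure. The couplings leading to it
come from~\cite{BKW76,GP23}. The closest earlier work is~\cite{DGO26}, where
boundary conditions force two repelling interfaces. We use none of its
results. The proof has three main steps.
\begin{itemize}
\item We reverse the orientation of one half of a long FK loop. This is the
familiar passage from loops to vortices in Coulomb gas theory~\cite{Nie84}.
Here it produces a primal and a dual ATRC connection that cannot cross.
\item We bound the probability of this pair without a renewal structure for
the pair. We record only through which windows, on a sparse family of lines,
each cluster passes. These events are monotone in opposite directions, so the
FKG inequality decouples them, and the overcounting costs only a constant.
\item In an ordered phase, the contribution of a long bubble could a priori
cancel in the truncated function. We exclude this by computing the covariance
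of the heights twice, once from $\phi^0$ and once from $\phi^1$.
\end{itemize}

\subsubsection*{Organisation of the article}
Section~\ref{sec:notation} fixes notation. Section~\ref{sec:atrc} states what
we use from~\cite{DGO25}. Section~\ref{sec:couplings} relates FK loops to ATRC
events. Section~\ref{sec:walks} contains the random walk estimates, which
Section~\ref{sec:two} applies to pairs of ATRC clusters. The theorems are
proved in Section~\ref{sec:proofs}.

\section{Notations and conventions}\label{sec:notation}

\noindent\textbf{Parameters.} We fix $q>4$ and write $\sqrt q=2\cosh\lambda$
with $\lambda>0$, so that $\cc=2\cosh(\lambda/2)$. The positive constants
$c,C$ may change from line to line and never depend on $x$.

\medskip\noindent\textbf{Sites and tiles.} The \emph{primal sites} are the
points of $\Z^2$. The \emph{dual sites} are the points
$y^*:=y+(\frac12,\frac12)$, $y\in\Z^2$. Edges are drawn as segments. A primal
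edge $e$ and its dual $e^*$ are the diagonals of a square \emph{tile}. A
\emph{side} $a$ of a tile joins a primal site $a_\bullet$ to a dual site
$a_\circ$ and belongs to two tiles.

\medskip\noindent\textbf{Loops.} Given an FK configuration $\omega$, draw two
arcs in each tile, each joining the midpoints of two adjacent sides. They turn
around the two dual corners if $e$ is open and around the two primal corners
otherwise. Under $\phi^0$ connection probabilities decay
exponentially~\cite{DGHMT21}, and duality exchanges $\phi^0$ and $\phi^1$.
Under both measures the arcs therefore form finite loops. We write $N_y$ for
the number of loops surrounding the site $y$, and $N_{yz}$ for the number
surrounding both $y$ and $z$.

\medskip\noindent\textbf{The function $\g$.} A vector $t$ is \emph{dual} to
$x\ne0$ if $t\cdot x=\nu(x)$ and $t\cdot z\le\nu(z)$ for all $z$. The norm
$\nu$ has the symmetries of $\Z^2$. Hence a vector $x$ with $x_1\ge|x_2|$ has
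a dual vector with $t_1\ge|t_2|$. With $\ee=(1,0)$, this gives
\begin{equation}\label{eq:g}
 \g(x+k\ee+z)\le C^{|z|}e^{-ck}\g(x)
 \qquad(x_1\ge|x_2|,\ k\ge0,\ z\in\R^2).
\end{equation}

\noindent\textbf{Covariances.} We use an observation of Newman~\cite{New80}.
If a measure is positively associated and the four functions $\tilde F\pm F$,
$\tilde G\pm G$ are all increasing, or all decreasing, then
\begin{equation}\label{eq:newman}
 |\Cov(F,G)|\le\Cov(\tilde F,\tilde G).
\end{equation}

\section{The Ashkin--Teller random-cluster model}\label{sec:atrc}

Let $E$ be the set of edges of a square box. Consider pairs $(\xi,\zeta)$ with
$\xi\subset E$ and $\zeta\subset E^*$ that are \emph{non-crossing}: no tile
contains an edge of both. Let $\mathrm{cyc}$ denote the dimension of the cycle
space, and define
\[
 \Phi_E(\xi,\zeta)\propto
 (\cc-2)^{|E|-|\xi|-|\zeta|}\,2^{\mathrm{cyc}(\xi)+\mathrm{cyc}(\zeta)} .
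\]
In the notation of~\cite{DGO25}, this is the self-dual ATRC measure with
$\coth2J=\cc$ and boundary conditions $(0,1)$, with $\xi=\omega_\tau$ and
$\zeta=\omega_{\tau\tau'}^*$. We use the following four results of that paper.

\medskip\noindent\textbf{(A1) Basic properties}
\cite[Lemma~3.1, Corollary~3.4 and Section~3.1]{DGO25}.
As the box grows, $\Phi_E$ converges to a translation-invariant measure $\Phi$
with finite energy. It is positively associated for the order in which $\xi$
increases and $\zeta$ decreases. Up to a shift by $(\frac12,\frac12)$, $\zeta$
has the same law as $\xi$.

\medskip\noindent\textbf{(A2) Ratio weak mixing}
\cite[Theorem~3.3]{DGO25}.
There are $c,\varepsilon_0>0$ with the following property. If the events
$A,B$ depend on finite sets of tiles $F,F'$, and
$\sum_{e\in F,f\in F'}e^{-c\,\mathrm{dist}(e,f)}\le\varepsilon_0$, then
$\Phi(A\cap B)\ge\frac12\Phi(A)\Phi(B)$.

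\medskip\noindent\textbf{(A3) One connection}
\cite[Theorems~3.6 and~7.1]{DGO25}.
There is a differentiable norm $\nu$ such that
\[
 \Phi\big(0\xleftrightarrow{\xi}x\big)\asymp(1+|x|)^{-1/2}e^{-\nu(x)},
\]
and $\nu(z)+\nu(y)-\nu(z+y)\ge c\,(|z|+|y|-|z+y|)$ for all $z,y$. Letting $y$
tend to infinity in the direction of $x$ gives, for $t$ dual to $x$,
\begin{equation}\label{eq:curv}
 \nu(z)-t\cdot z\ge c\,\big(|z|-z\cdot x/|x|\big).
\end{equation}

\noindent\textbf{(A4) Renewal structure} \cite[Theorem~7.1]{DGO25}.
Let $s$ be a unit vector with dual vector $t$. There are a convex cone $\calY$
on which $t\cdot z\ge c|z|$, and probability measures $p_L,p,p_R$ on
\emph{pieces}. A piece is a finite connected graph containing $0$ and a marked
vertex $X$, its displacement. Pieces are concatenated by attaching each one at
the marked vertex of the previous one. They have these properties.
\begin{itemize}
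\item A $p_L$-piece lies in $X-\calY$, a $p_R$-piece lies in $\calY$, and a
$p$-piece lies in $\calY\cap(X-\calY)$ and has $X\ne0$.
\item Under all three measures $X$ has exponential tails. Under $p$ its mean
is a positive multiple of $s$, and its law is aperiodic (by the finite-energy
bound in the cited theorem).
\item Let $\mathsf R_x$ be the measure
$\sum_{L\ge0}p_L\otimes p^{\otimes L}\otimes p_R$ restricted to total
displacement $x$. Let $\mathcal C$ be the $\xi$-cluster of $0$. For $x/|x|$
near $s$, the measure
$e^{t\cdot x}\Phi(\mathcal C\in\cdot\,;x\in\mathcal C)$ is within total
variation $Ce^{-c|x|}$ of a fixed positive multiple of the image of
$\mathsf R_x$ under concatenation.
\end{itemize}

\section{Couplings and long loops}\label{sec:couplings}

\subsection{The six-vertex model}
A \emph{height function} $h$ is an integer function on sites, even on primal
sites, such that $\sg(a):=h(a_\circ)-h(a_\bullet)=\pm1$ on every side $a$. On
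each tile, one of three things happens: the sign $\sg$ is constant, it changes
exactly across $e$, or it changes exactly across $e^*$. This is the \emph{ice
rule}. A tile has weight $\cc$ in the first case and $1$ in the others.

Let $\HF_E$ be the measure given by the product of these weights over the
tiles of $E$, with $h\in\{0,1\}$ on the corners of all other tiles. As the box
grows, $\HF_E$ converges to a positively associated measure $\HF$;
see~\cite{GP23} and~\cite[Proposition~5.8]{DGO25}.

\subsection{From heights to the ATRC model}
Let $\eta$ and $\eta'$ be the sets of primal and dual edges across which $\sg$
changes. The map $h\mapsto(\eta,\eta')$ is a bijection onto non-crossing pairs
of even subgraphs of $E$ and $E^*$. More generally, put
\[
 Z(A,A'):=\sum\cc^{|E|-|\eta|-|\eta'|},
\]
summed over non-crossing pairs whose sets of odd vertices are $A$ and $A'$.
Then $Z(\emptyset,\emptyset)$ is the partition function of $\HF_E$.

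On each tile without an edge of $\eta$ or $\eta'$, write $\cc=1+1+(\cc-2)$ and
accordingly add $e$, add $e^*$, or add nothing. This produces a non-crossing
pair $\xi\supset\eta$, $\zeta\supset\eta'$. The graph $\xi$ has
$2^{\mathrm{cyc}(\xi)}$ even subgraphs. The number of its subgraphs with odd
set $\{u,v\}$ is the same if $u$ and $v$ are connected, and zero otherwise.
Therefore
\begin{equation}\label{eq:sources}
 \frac{Z(\{u,v\},\{u',v'\})}{Z(\emptyset,\emptyset)}
 =\Phi_E\big(u\xleftrightarrow{\xi}v,\ u'\xleftrightarrow{\zeta}v'\big).
\end{equation}
The same expansion couples $\HF_E$ with $\Phi_E$ by a local rule, as
in~\cite[Lemma~5.4]{DGO25}. Given $(\xi,\zeta)$, the graph $\eta$ is a uniform
even subgraph of $\xi$.

\subsection{From heights to FK percolation}
To \emph{split} a tile, choose its two arcs so that each joins two sides of
equal sign. An arc of sign $\sg$ has weight $e^{\lambda\sg/4}$ if it turns
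around a primal corner and $e^{-\lambda\sg/4}$ if it turns around a dual
corner. The weights of the splittings of a tile add up to its six-vertex
weight. The sign is constant along a loop, and the arc weights of a loop
multiply to $e^{\lambda}$ or $e^{-\lambda}$, depending on that sign.

Sample $h$ from $\HF$ and split the tiles independently, in proportion to
these weights. By the Baxter--Kelland--Wu coupling~\cite{BKW76,GP23}, see
also~\cite[Section~5.1]{DGO25}, the resulting configuration $\omega$ has law
$\phi^0$. With $-\lambda$ in place of $\lambda$, it has law $\phi^1$. Given
$\omega$,
\begin{equation}\label{eq:bkw}
 h(y)=1-\sum_{\ell\text{ around }y}\varsigma_\ell\quad\text{for }\phi^0,
 \qquad
 h(y)=\sum_{\ell\text{ around }y}\varsigma_\ell\quad\text{for }\phi^1,
\end{equation}
where the $\varsigma_\ell$ are independent and equal $\pm1$ with probability
$e^{\pm\lambda}/\sqrt q$.

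\subsection{Two comparisons}

\begin{lemma}\label{lem:reverse}
Let $a,b$ be sides without a common endpoint, and let $i\in\{0,1\}$. Then
\[
 \phi^i(\text{one loop crosses both $a$ and $b$})\le\tfrac{\sqrt q}2\,
 \Phi\big(a_\bullet\xleftrightarrow{\xi}b_\bullet,\
 a_\circ\xleftrightarrow{\zeta}b_\circ\big).
\]
\end{lemma}

\begin{proof}
Work under $\HF_E$ for a large box, with all tiles of $E$ split. Suppose that
a loop crosses $a$ and $b$ and avoids the sides of the tiles outside $E$. Its
two possible signs have total weight $\sqrt q$.

Cut the loop at $a$ and $b$ into two paths and give them opposite signs,
leaving everything else unchanged. The two ways of doing so have weights $w$
and $1/w$ for some $w>0$, hence total weight at least $2$.

In the new configuration every tile obeys the ice rule, but the two tiles
containing $a$ assign opposite signs to $a$, and likewise for $b$. Going
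around each site, we see that $\eta$ is odd exactly at $a_\bullet,b_\bullet$
and $\eta'$ is odd exactly at $a_\circ,b_\circ$. The pair $(\eta,\eta')$
determines all the signs, and the arcs have not been changed. Summing over
splittings, the $\HF_E$-probability of our event is at most $\sqrt q/2$ times
the ratio in~\eqref{eq:sources}.

Now let the box grow. Splitting is a local operation, loops are finite, and so
are the clusters of $\xi$ and $\zeta$ by (A3). Both sides therefore pass to
the limit.
\end{proof}

A \emph{face} of $\xi$ is a connected component of the dual lattice after the
edges crossing $\xi$ are removed.

\begin{lemma}\label{lem:face}
For dual sites $y,z$,
\[
 \Phi(\text{$y,z$ lie in one finite face of $\xi$})
 \le2\,\phi^0(\text{an open circuit surrounds $y$ and $z$}).
\]
\end{lemma}

\begin{proof}
On dual sites, $h$ changes by $\pm2$ across edges of $\eta$ and is constant
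across other edges. So it is constant on each face of $\xi$. Adding the
boundary of a finite face to $\eta$, modulo two, preserves the conditional law
of $\eta$ and changes $h$ on that face by $2$ modulo $4$. Hence, given that a
fixed finite set is a face, $h\equiv3\pmod4$ on it with probability $1/2$.
This statement is local, so it holds in infinite volume.

With at least half the probability on the left, then, $y$ and $z$ are joined
by a path of dual sites on which $h\ne1$. By~\eqref{eq:bkw}, under the
coupling with $\phi^0$ this path avoids the infinite dual cluster. It thus
lies in a single component of the complement of that cluster. The boundary of
this component is an open circuit.
\end{proof}

\section{Random walk picture}\label{sec:walks}

\subsection{Bridges}
Fix $x$ with $|x|$ large, and apply (A4) with $s$ close to $x/|x|$. The
function $\vartheta\mapsto p[e^{\vartheta\cdot X}]$ is analytic and strictly
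convex near $0$. The normals to its level curve through $0$ therefore cover a
neighbourhood of $s$. Thus we can tilt $p_L,p,p_R$ by $e^{\vartheta\cdot X}$,
with $\vartheta$ small, so that $p$ remains a probability measure and its mean
displacement is parallel to $x$. After renormalising $p_L$ and $p_R$, this
only multiplies $\mathsf R_x$ by a constant. If the neighbourhood is small,
the error in (A4) remains exponentially small. Finitely many neighbourhoods
cover the circle, so all constants below are uniform in the direction of $x$.

We use two linear coordinates. The \emph{time} $\tim(z)$ is the multiple of
$t\cdot z$ for which $p[\tim(X)]=1$. The transversal coordinate is
$\yy(z):=\det(x,z)/|x|$, so that $p[\yy(X)]=0$. Put
\[
 n:=\tim(x)\asymp|x|,\qquad m:=\lfloor n/8\rfloor .
\]
A $p$-piece has $\tim(X)\ge c$ and diameter at most $C\tim(X)$.

Let $\mathsf G(z)$ be the probability that a concatenation of independent
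$p$-pieces has a junction at $z$. Let $\mathsf G^{\rm tube}(z)$ be the
probability that, in addition, the pieces before this junction stay within
$\yy$-distance $\sqrt n/10$ of the segment $[0,z]$. By the local limit
theorem,
\begin{align}
 \mathsf G(z)&\le C(1+|z|)^{-1/2},\label{eq:green}\\
 \mathsf G^{\rm tube}(z)&\ge c_K\,n^{-1/2}
 \quad\text{if }\tim(z)\in[n/2,n],\ |\yy(z)|\le K\sqrt n,\label{eq:tube}
\end{align}
the second bound holding for $n$ large depending on $K$. Indeed, there are of
order $\sqrt n$ values of $L$ for which $L$ steps end at $z$ with probability
at least $c_K/n$. The walk so conditioned converges to a Brownian
bridge~\cite{Lig68}, and pieces larger than $n^{1/4}$ are negligible.

Consequently $\mathsf R_x$ has mass $Z_x\asymp n^{-1/2}$. We call
$\mathsf R_x/Z_x$ the \emph{bridge}. By (A4), the $\xi$-cluster of $0$
conditioned to contain $x$ is within total variation $e^{-cn}$ of the bridge.

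\subsection{Half-chains}
Read from $0$, the bridge consists of a piece $\gamma_0$ followed by
$p$-pieces. Read from $x$, after the map $z\mapsto x-z$, it consists of pieces
with the same confinement properties and the same step law. A
\emph{half-chain} is the infinite concatenation $\calK$ of independent pieces
$\gamma_0,\gamma_1,\dots$ of either kind. Write
$S_k:=X(\gamma_0)+\dots+X(\gamma_k)$. The set $\calK\cap\{\tim\le k\}$ is
determined by the first $Ck$ pieces.

On $\{L\ge2m\}$, the pieces of index at most $m$ at the two ends of the bridge
have density
\begin{equation}\label{eq:density}
 Z_x^{-1}\,\mathsf G(x-S_m-\tilde S_m)
\end{equation}
with respect to two independent half-chains $\calK,\tilde\calK$.

We call $\calK$ \emph{regular at $k$} if $|\tim(S_k)-k|\le k^{2/3}$ and if, in
the slab $\{|\tim-k|\le k^{5/6}\}$,
\begin{itemize}
\item every point $z\in\calK$ satisfies $|\yy(z)-\yy(S_k)|\le k^{0.45}$;
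\item every piece meeting the slab has diameter at most $k^{0.1}$.
\end{itemize}
This event depends on the first $Ck$ pieces and fails with probability at most
$Ce^{-k^c}$. Indeed, by Bernstein's inequality, outside an event of this
probability the pieces meeting the slab have indices within $2k^{5/6}$ of $k$,
these pieces are small, and $\yy(S_i)$ varies by less than $k^{0.44}$ over
these indices.

In the next three lemmas, $\calK$ and $\calK'$ are independent half-chains of
the same kind, and $D_k:=\yy(S_k)-\yy(S_k')$.

\begin{lemma}\label{lem:weight}
Let $Y\ge0$ depend on the first $k\ge1$ pieces of both half-chains. For
$A\ge0$ and $M\ge1$,
\[
 \E\big[Y;\ D_i\ge-Ai^{0.45}\text{ for all }i\in[k,M]\big]
 \le C_A\,k\,\|Y\|_2\,M^{-1/2}.
\]
\end{lemma}

\begin{proof}
The bound is trivial if $k>M/2$. Otherwise condition on those pieces and apply
Lemma~\ref{lem:app}(i) to $(D_{k+i}-D_k)_{i\le M/2}$ with
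$r=1+|D_k|+Ak^{0.45}$. Conclude by Cauchy--Schwarz.
\end{proof}

Let $\ell_j:=\{\tim=j^5\}$. Denote by $W_j$ and $W_j'$ the $\yy$-diameters of
$\calK\cap\ell_j$ and $\calK'\cap\ell_j$.

\begin{lemma}\label{lem:upper}
There is $j_0$ such that the following holds for all $J\ge j_0$. Let $O$ be
the event that
\[
 \max\yy(\calK\cap\ell_j)\ge\min\yy(\calK'\cap\ell_j)-2j^2
 \qquad\text{for all }j\in[j_0,J].
\]
Then
\[
 \E\Big[\ind_O\prod_{j=j_0}^J\Big(1+\frac{W_j}{j^2}\Big)
 \Big(1+\frac{W'_j}{j^2}\Big)\Big]\le C J^{-5/2}.
\]
The same holds if either half-chain is translated by a vector of length at
most $1$.
\end{lemma}

\begin{proof}
Let $\Pi$ be the product, and $\Pi_k$ the product of its factors with
$j^5\le k$.

The line $\ell_j$ meets $\gamma_0$ in a set of diameter at most
$C|X(\gamma_0)|$. Since time steps are bounded below, the expected number of
later pieces that meet $\ell_j$ and have $|X|>r$ is at most
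$Cp[|X|;|X|>r]$. So the $W_j$ have uniform exponential tails. We have
$\Pi^4\le\exp\big(4\sum_j(W_j+W_j')/j^2\big)$. Jensen's inequality, with
weights proportional to $j^{-2}$, then gives $\|\Pi\|_4\le C$ once $j_0$ is
large.

Let $T$ be the largest $k\in(j_0^5,J^5]$ at which one of the half-chains is
not regular, and let $T=j_0^5$ if there is none. For $j^5>T$ we have
$W_j,W_j'\le Cj^{1/2}$, so $\Pi\le C\Pi_T$.

Let $T<i\le J^5$, and choose $j$ with $j^5\le i<(j+1)^5$. For $j_0$ large, the
line $\ell_j$ lies in the slab of time $i$. On $O$, regularity at $i$ gives
\[
 D_i\ge-2i^{0.45}-2j^2\ge-4i^{0.45}.
\]
For $k>j_0^5$, apply Lemma~\ref{lem:weight} to $\Pi_k$ times the indicator
that regularity fails at $k$. This variable depends on the first $Ck$ pieces,
so
\[
 \E[\Pi;\,O,\,T=k]\le Ck\,e^{-k^c/4}J^{-5/2}.
\]
The same lemma bounds the term $T=j_0^5$ by $CJ^{-5/2}$. It remains to sum
over $k$. A bounded translation changes only the constants.
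\end{proof}

\begin{lemma}\label{lem:lower}
There are constants $r,K,k_0$ such that, with probability at least
$cn^{-1/2}$, the pieces of index at most $m$ satisfy the following.
\begin{enumerate}
\item[(a)] $\gamma_0$ and $\gamma_0'$ have diameter at most $r$.
\item[(b)] $D_k\ge k^{0.48}-r$ for all $k\le m$, and $D_m\ge\sqrt n$.
\item[(c)] $|\yy(S_m)|\le K\sqrt n$ and $|\yy(S'_m)|\le K\sqrt n$.
\item[(d)] Both half-chains, truncated at index $m$, are regular at every
$k\in[k_0,m]$.
\end{enumerate}
\end{lemma}

\begin{proof}
With probability bounded below, $\gamma_0$ and $\gamma_0'$ have bounded
diameter. Condition on them. Let $T$ be the stopping time of
Lemma~\ref{lem:app}(ii) for the walk $D_k-D_0$, with $\alpha=0.48$. The events
$\{T>m\}$ and $\{D_m\ge\sqrt n\}$ are increasing in the increments of $D$. By
Harris' inequality and the central limit theorem, their intersection has
probability at least $c_1n^{-1/2}$. It implies (b) if $r$ is large.

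By optional stopping,
\[
 \E\big[\yy(S_m-S_0)^2;\,T>m\big]\le C\,\E[T\wedge m]\le C\sqrt n .
\]
So the probability that $T>m$ and (c) fails is at most $CK^{-2}n^{-1/2}$. By
Lemma~\ref{lem:weight}, the probability that $T>m$ and (d) fails is at most
$Cn^{-1/2}\sum_{k\ge k_0}ke^{-k^c/2}$. For $K$ and $k_0$ large, both bounds
are less than $c_1n^{-1/2}/3$.
\end{proof}

\section{Two long clusters in the ATRC model}\label{sec:two}

\subsection{Upper bound}

\begin{proposition}\label{prop:upper}
For all sides $a,b$,
\[
 \Phi\big(a_\bullet\xleftrightarrow{\xi}b_\bullet,\
 a_\circ\xleftrightarrow{\zeta}b_\circ\big)\le C\,\g(b_\bullet-a_\bullet).
\]
\end{proposition}

\begin{proof}
We may assume that $a_\bullet=0$ and that $x:=b_\bullet$ is large. Let $J$ be
the largest integer with $J^5\le m/2$, and consider the lines
\[
 \{\tim=j^5\}\quad\text{and}\quad\{\tim=n-j^5\},\qquad j_0\le j\le J .
\]
Cut each line of index $j$ into intervals of $\yy$-length $j^2$, called
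\emph{gates}, using a uniformly random offset. Do this twice, once for $\xi$
and once for $\zeta$, with all offsets independent.

By (A3), we can choose $A$ so that the two clusters stay in the ball of radius
$An$ except with probability $e^{-3\nu(x)}$. We discard this event, and keep
only the gates meeting the ball.

An \emph{itinerary} is a choice of one gate on each line. For an itinerary $I$
of $\xi$-gates, let $\mathcal A_I$ be the event that the $\xi$-cluster of $0$
contains $x$ and meets every gate of $I$. Define $\mathcal A'_{I'}$ in the
same way for the $\zeta$-cluster of $a_\circ$ and the site $b_\circ$. Say that
$I$ is \emph{above} $I'$ if, on every line, the top of the gate of $I$ is at
least as high as the bottom of the gate of $I'$. Call $(I,I')$ \emph{ordered}
if one of them is above the other.

\smallskip\noindent\emph{Step 1: decoupling.}
If both connections occur, each contains a crossing of the strip between the
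first and the last line. The two crossings are disjoint, so one of them
separates the other from $\yy=+\infty$ in the strip. On each line, the first
crossing then has a point above a point of the second. Hence
$\mathcal A_I\cap\mathcal A'_{I'}$ occurs for some ordered pair.

The event $\mathcal A_I$ is increasing in $\xi$, and $\mathcal A'_{I'}$ is
increasing in $\zeta$. By (A1) they are negatively correlated. The probability
to be estimated is therefore at most
\[
 e^{-3\nu(x)}+\sum_{(I,I')\text{ ordered}}\Phi(\mathcal A_I)\,\Phi(\mathcal A'_{I'}).
\]
By FKG and finite energy, we may now replace $b_\circ$ by $a_\circ+x$ at the
cost of a constant factor. The sum becomes
\[
 \Phi\big(0\xleftrightarrow{\xi}x\big)^2\;\E[\mathcal N].
\]
Here $\mathcal N$ is the number of ordered pairs of itineraries followed by
two \emph{independent} clusters, each conditioned to have displacement $x$,
the second being translated by $a_\circ$. By (A3), it suffices to prove that
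the average of $\E[\mathcal N]$ over the offsets is at most $C/n$.

\smallskip\noindent\emph{Step 2: overcounting.}
Deterministically, $\mathcal N\le\exp(Cn^{1/5}\ln n)$. Events of probability
$e^{-cn}$ are thus negligible. So we may replace the clusters by bridges. We
may also assume that both bridges have $L\ge2m$ and
$\tim(S_m),\tim(\tilde S_m)\in[2m/3,2m]$. Then the lines near either end meet
only the pieces of index at most $m$ at that end. Moreover, the
density~\eqref{eq:density} is bounded, by~\eqref{eq:green}.

Clearly $\mathcal N$ is at most the product, over both clusters and all lines,
of the number of gates met. A set of $\yy$-diameter $W$ on a line of index $j$
meets on average at most $1+W/j^2$ gates. Furthermore, if $\mathcal N\ge1$,
then at each end the event $O$ of Lemma~\ref{lem:upper} occurs for one of the
two orders of the half-chains. This event does not depend on the offsets.

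We average over the offsets and apply Lemma~\ref{lem:upper} at the two ends,
which are now independent. This gives
\[
 \E[\mathcal N]\le C\big(J^{-5/2}\big)^2+e^{-cn}\le C/n .\qedhere
\]
\end{proof}

\subsection{Lower bound}

\begin{proposition}\label{prop:lower}
There is $R$ such that, for every large $x\in\Z^2$, there exist dual sites
$y,z$ with $|y|\le R$, $|z-x|\le R$ and
\[
 \Phi(\text{$y,z$ lie in one finite face of $\xi$})\ge c\,\g(x).
\]
\end{proposition}

\begin{proof}
Take two independent bridges. At each end, impose the event of
Lemma~\ref{lem:lower}, with the first bridge above the second. Require the
middle part of each bridge to stay in its tube, as in~\eqref{eq:tube}. These
conditions have probability at least
\[
 Z_x^{-2}\,(cn^{-1/2})^2\,(c_{2K}n^{-1/2})^2\ge c/n .
\]
Let $M$ be a large constant. Choose $w\in\Z^2$ with $\yy(w)=M+O(1)$ and
$\tim(w)=O(1)$. Translate the first bridge by $w$ and the second by $-w$, and
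call the resulting graphs $C^+$ and $C^-$. Put
$d(z):=\min(|\tim(z)|,|n-\tim(z)|)$. We claim that, for $M$ large and then $n$
large,
\begin{equation}\label{eq:sep}
 \mathrm{dist}(z,C^-)\ge(M+d(z))^{1/3}\qquad\text{for all }z\in C^+ .
\end{equation}
By symmetry, assume that $\tim(z)\le n/2$. There are three cases.
\begin{itemize}
\item Let $\tim(z)\le c_1M$, with $c_1$ a small constant. By (a), $C^\pm$ lies
within bounded distance of $\pm w+\calY$. Up to time $2c_1M$ we therefore have
$\pm\yy\ge M/2$ on $C^\pm$, and the distance is at least $cM$.
\item Let $c_1M\le\tim(z)\le m-m^{5/6}/2$, and put $k=\lfloor\tim(z)\rfloor$.
By (d), the points $z'\in C^-$ with $|\tim(z')-k|\le k^{5/6}/4$ belong to
pieces of index at most $m$, and so does $z$. By (b) and (d), they satisfy
$\yy(z)-\yy(z')\ge k^{0.48}-r-2k^{0.45}$. All other points of $C^-$ are at
distance at least $ck^{5/6}$.
\item Let $\tim(z)\ge m-m^{5/6}/2$. Consider the slab
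$\{m-\frac34m^{5/6}\le\tim\le n-m+\frac34m^{5/6}\}$. In it, by (c), (d) and
the tube condition, each graph lies within $\sqrt n/10+o(\sqrt n)$ of the axis
of its tube. By (b), the two axes are at least $(1-o(1))\sqrt n$ apart there.
The distance is thus at least $c\sqrt n$.
\end{itemize}
This proves~\eqref{eq:sep}.

The graph $C^+$ has at most $C(1+u)^2$ vertices with $d(z)\le u$.
By~\eqref{eq:sep}, for $M$ large the tiles touching $C^+$ and those touching
$C^-$ satisfy the hypothesis of (A2). Apply (A2) to the events that $C^+$ and
$C^-$ are clusters of $\xi$, and sum over such pairs. With probability at
least
\[
 \tfrac cn\,\Phi\big(0\xleftrightarrow{\xi}x\big)^2\ge c\,\g(x),
\]
the configuration $\xi$ has two distinct clusters $C^\pm$ containing $\pm w$
and $x\pm w$.

Choose lattice paths $P_0$ and $P_1$ from $C^+$ to $C^-$, within distance $CM$
of $0$ and $x$ respectively, that meet the two clusters only at their
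endpoints. Add their edges to $\xi$, removing the dual edges from $\zeta$. By
finite energy this costs a constant factor. The new $\xi$ contains a circuit
$\Gamma$ made of $P_0$, $P_1$ and paths in $C^+$ and $C^-$.

Some dual circuit, made of edges dual to the edge boundary of $C^+$, separates
$C^+$ from $C^-$. It crosses $\Gamma$ exactly twice, at the first edges of
$P_0$ and $P_1$. Its arc inside $\Gamma$ crosses no edge of the new $\xi$, so
the two ends of this arc lie in one finite face. There are boundedly many
possibilities for these ends, and one of them gives the result.
\end{proof}

\section{Proofs of Theorems~\ref{thm:fk} and~\ref{thm:local}}\label{sec:proofs}

Throughout, $o(\cdot)$ refers to $|x|\to\infty$. By symmetry we assume, when
convenient, that $x_1\ge|x_2|$.

\subsection{Loops around two sites}

\begin{lemma}\label{lem:loops}
Under $\phi^0$ and $\phi^1$, the variable $N_y$ has all exponential moments.
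There is a function $\varepsilon(r)\to0$ as $r\to\infty$ such that, for all
sites $y,z$ and $k\ge1$,
\[
 \E[N_{yz}]\le C\,\g(z-y),\qquad
 \PP(N_{yz}\ge k)\le C\,\g(z-y)\,\varepsilon(|z-y|)^{k-1}.
\]
\end{lemma}

\begin{proof}
Condition on the $j$ outermost loops around $y$. Inside the last one, either
the primal or the dual configuration has a free FK law, which is dominated by
$\phi^0$. The next loop is the outer boundary of one of its clusters. By
exponential decay, that loop has diameter at least $r$ with conditional
probability at most some $\varepsilon(r)\to0$.

If $N_y\ge2k$, the $k$ outermost loops have diameter at least $ck$. This has
probability at most $\varepsilon(ck)^k$, which proves the first claim. The
same conditioning shows that the last bound follows from the bound on
$\E[N_{yz}]$.

For the latter, we may assume that $x:=z-y$ is large and $x_1\ge|x_2|$. Draw a
zigzag path of sides going left from $y$, and one going right from $z$. A loop
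around both sites crosses a side $a$ of the first path and a side $b$ of the
second. Sum over $a$ and $b$, using Lemma~\ref{lem:reverse},
Proposition~\ref{prop:upper} and~\eqref{eq:g}:
\[
 \E[N_{yz}]\le C\sum_{k,l\ge0}\g(x+(k+l)\ee)\le C\,\g(x).\qedhere
\]
\end{proof}

\subsection{The disordered phase}
Under $\phi^0$, a cluster containing $0$ and $x$ is finite, so its outer loop
surrounds both points. Lemma~\ref{lem:loops} gives
$\phi^0(0\leftrightarrow x)\le C\g(x)$.

For the lower bound we may assume that $x$ is large. By
Proposition~\ref{prop:lower} and Lemma~\ref{lem:face}, with probability at
least $c\g(x)$ an open circuit surrounds $y$ and $z$. Such a circuit crosses
the horizontal half-lines to the left of $y$ and to the right of $z$. Hence
\[
 c\,\g(x)\le\sum_{k\ge1}k\;\phi^0(0\leftrightarrow z-y+k\ee).
\]
By the upper bound and~\eqref{eq:g}, the terms with $k$ beyond a large
constant contribute at most half of the left side. So
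$\phi^0(0\leftrightarrow x')\ge c\g(x)$ for some $x'$ at bounded distance from
$x$. FKG and finite energy now give $\phi^0(0\leftrightarrow x)\ge c\g(x)$.
\qed

\subsection{Upper bounds on truncated correlations}
The signs in~\eqref{eq:bkw} satisfy
$\E[e^{u\varsigma}]=\cosh(\lambda+u)/\cosh\lambda$. In particular
$\E[e^{-2\lambda\varsigma}]=1$ and
$\E[\varsigma e^{-2\lambda\varsigma}]=-\E[\varsigma]=-\tanh\lambda$. Put
$\rho:=\cosh3\lambda/\cosh\lambda$. Conditioning on $\omega$ gives
\begin{align}
 \Cov\big(-e^{-2\lambda h(y)},h(z)\big)&=2\tanh\lambda\;\phi^1[N_{yz}],\label{eq:id1}\\
 \Cov\big(e^{2\lambda(h(y)-1)},h(z)\big)&=2\tanh\lambda\;\phi^0[N_{yz}],\label{eq:id2}\\
 \Cov\big(e^{-2\lambda h(y)},e^{-2\lambda h(z)}\big)&=\phi^1[\rho^{N_{yz}}]-1.\label{eq:id3}
\end{align}
By Lemma~\ref{lem:loops}, all moments involved are finite, and all three
quantities are at most $C\g(z-y)$.

\begin{proof}[Proof of Theorem~\ref{thm:local}]
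The function $k\mapsto e^{2\lambda(k-1)}-e^{-2\lambda k}$ has derivative
bounded below by a positive constant. So the bound on $\Cov(h(y),h(z))$
follows from positive association, \eqref{eq:id1} and~\eqref{eq:id2}.

Given $h$, tiles are split independently. For large $x$, the covariance of $F$
and $G_x$ therefore equals that of $\E[F\mid h]$ and $\E[G_x\mid h]$. Each of
these is a bounded function of finitely many heights.
Apply~\eqref{eq:newman}, with $\tilde F$ and $\tilde G$ large multiples of the
sums of those heights.
\end{proof}

We turn to the upper bound in the ordered phase. Let $u=-\lambda+i\pi/2$, so
that $F(k):=e^{uk}$ is real on even integers. Use the coupling with $\phi^1$.
In $\E[F(h(0))F(h(x))\mid\omega]$, a loop around exactly one of $0,x$
contributes the factor $0$, and a loop around both contributes $-1$. No loop
separates $0$ from $x$ exactly when they are connected, and then $N_{0x}$ is
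even. Similarly $\E[F(h(0))]=\phi^1(N_0=0)=\theta$. Thus
\[
 \phi^1(0\leftrightarrow x)-\theta^2=\Cov\big(F(h(0)),F(h(x))\big).
\]
We have $|F(k+2)-F(k)|\le1+e^{-2\lambda k}$. So~\eqref{eq:newman} applies with
$\tilde F(k)=C(k-e^{-2\lambda k})$. By~\eqref{eq:id1}, \eqref{eq:id3} and
Theorem~\ref{thm:local},
\begin{equation}\label{eq:ordup}
 \phi^1(0\leftrightarrow x)-\theta^2\le C\,\g(x).
\end{equation}

\subsection{Lower bound in the ordered phase}
Unless indicated otherwise, we work under $\phi^1$. Let $\calI$ be the vertex
set of the infinite cluster, let $H:=\Z^2\setminus\calI$, and put
\[
 \kappa(x):=\Cov(\ind_{0\in\calI},\ind_{x\in\calI}).
\]
By FKG, finite energy and~\eqref{eq:ordup},
\[
 0\le\kappa(x)<\phi^1(0\leftrightarrow x)-\theta^2\le C\g(x).
\]
It therefore suffices to prove that $\kappa(x)\ge c\g(x)$ for large $x$.

\medskip\noindent\textbf{Step 1: nesting numbers are correlated.}
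Computing the covariance of $h(0)$ and $h(x)$ from the two formulas
in~\eqref{eq:bkw} gives, for both $i=0$ and $i=1$,
\[
 \cosh^2\!\lambda\;\Cov(h(0),h(x))
 =\phi^i[N_{0x}]+\sinh^2\!\lambda\;\Cov_{\phi^i}(N_0,N_x).
\]
Subtracting the two identities and using duality, we obtain
\begin{equation}\label{eq:twice}
 \sinh^2\!\lambda\,\big(\Cov(N_0,N_x)-\Cov(N_{0^*},N_{x^*})\big)
 =\phi^0[N_{0x}]-\phi^0[N_{0^*x^*}].
\end{equation}
Let $P(x):=\phi^0(N_{0x}\ge1)$. Then $P(x)\asymp\g(x)$, by
Lemma~\ref{lem:loops} and the result for the disordered phase.

Under $\phi^0$, an outermost loop is the outer boundary of a primal cluster.
If it surrounds a dual site, it also surrounds the four neighbouring primal
sites. Hence $\phi^0(N_{0^*x^*}\ge1)\le P(x+\ee)$. By Lemma~\ref{lem:loops},
the right side of~\eqref{eq:twice} is at least
\[
 P(x)-P(x+\ee)-o(\g(x)).
\]
For a large constant $k_1$, \eqref{eq:g} gives
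$P(x)-P(x+k_1\ee)\ge c\g(x)$. So there are $x'=x+k\ee$ with $0\le k<k_1$, and
$y\in\{0,0^*\}$, such that
\begin{equation}\label{eq:step1}
 |\Cov(N_y,N_{y+x'})|\ge c\,\g(x).
\end{equation}

\noindent\textbf{Step 2: conditioning on $H$.}
The components of $H$ are finite. Given $H$, the edges inside it have the free
law $\phi^0_H$. Let $M_y$ be the number of finite clusters that surround $y$
without containing it. Then $N_y=2\cdot\ind_{y\in H}+2M_y$ if $y$ is primal,
and $N_y=1+2M_y$ if $y$ is dual. For $S\subset\Z^2$ with finite components,
set
\[
 f_y(S):=\ind_{y\in S}+\phi^0_S[M_y].
\]
We claim that, for every such $S$ and every $z\in\Z^2$,
\begin{equation}\label{eq:lip}
 |f_y(S\cup\{z\})-f_y(S)|\le C\,\g(z-y).
\end{equation}
By exploring the cluster of $z$, couple $\omega\sim\phi^0_{S\cup\{z\}}$ and
$\omega'\sim\phi^0_S$ so that $\omega'\le\omega$, and so that they agree
outside the $\omega$-cluster of $z$. If their values of $M_y$ differ by at
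least $k\ge1$, this cluster contains $k$ disjoint circuits around $y$.
Consider the half-line from $y$ in the coordinate direction closest to $y-z$.
The cluster meets it at distance at least $k-1$ from $y$. Since
$\phi^0_{S\cup\{z\}}$ is dominated by $\phi^0$, this has probability at most
$Ce^{-ck}\g(z-y)$, by~\eqref{eq:g} and the upper bound in the disordered
phase. Summing over $k$ proves~\eqref{eq:lip}. In particular, $f_y$ is
bounded.

Next, $\Cov_{\phi^0_S}(M_y,M_{y+x})=o(1)$ uniformly in $S$. Indeed, this
covariance equals
\[
 \sum_{Q}\phi^0_S(Q\text{ is a cluster})\,
 \Big(\ind_{Q\text{ counts for }M_{y+x}}
 +\phi^0_{S\setminus Q}[M_{y+x}]-\phi^0_S[M_{y+x}]\Big),
\]
where $Q$ ranges over the possible clusters counted by $M_y$.
By~\eqref{eq:lip}, the bracket is bounded, and it is $o(1)$ if $Q$ has
diameter at most $|x|/2$. By exponential decay, the expected number of larger
clusters around $y$ is $o(1)$.

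At most one component of $H$ contains or surrounds $y$. Call it $H_y$. Given
$H$, the variable $M_y$ depends only on the edges in $H_y$. If $z\in H_y$,
then $N_{yz}\ge1$. Likewise, if $H_y=H_{y+x}$, then $N_{y,y+x}\ge1$, which has
probability at most $C\g(x)$. The expected conditional covariance given $H$ is
therefore $o(\g(x))$, and
\begin{equation}\label{eq:step2}
 \Cov(N_y,N_{y+x})=4\Cov\big(f_y(H),f_{y+x}(H)\big)+o(\g(x)).
\end{equation}

\noindent\textbf{Step 3: reduction to $\kappa$.}
Let $B_y:=\{z:\nu(z-y)\le0.6\,\nu(x)\}$, and put
\[
 \delta:=\sum_{z\in\Z^2\setminus B_y}\g(z-y)\le C|x|\,e^{-1.2\nu(x)}.
\]
By~\eqref{eq:lip}, $f_y(H)$ and $f_y(H\cap B_y)$ differ by at most $C\delta$.
They differ only if $H_y\not\subset B_y$, which has probability at most
$C\delta$ by Lemma~\ref{lem:loops}. As $\delta^2=o(\g(x))$, we may make this
truncation in both factors of~\eqref{eq:step2}.

The indicators $\ind_{z\in H}$ are decreasing in $\omega$.
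By~\eqref{eq:newman} and~\eqref{eq:lip},
\begin{equation}\label{eq:conv}
 |\Cov(N_y,N_{y+x})|\le C\sum_{u,v}\g(u)\,\g(v)\,\kappa(x-u-v)+o(\g(x)).
\end{equation}
Here $u\in\Z^2-y$ and $v\in\Z^2+y$, with $\nu(u),\nu(v)\le0.6\,\nu(x)$.

We show that the terms with $\max(|u|,|v|)>R$ contribute at most
$C(R^{-1/2}+|x|^{-1/2})\g(x)$. Let $t$ be dual to $x$ and put
$\hat\g(u):=e^{2t\cdot u}\g(u)$. By~\eqref{eq:curv}, the sum of $\hat\g$ over
$r\le|u|<r+1$ is at most $C(1+r)^{-3/2}$. Hence $\hat\g$ is summable, and its
tail beyond $R$ is at most $CR^{-1/2}$. With $w=x-u-v$, each term is at most
\[
 Ce^{-2\nu(x)}\,\hat\g(u)\hat\g(v)\hat\g(w).
\]
One of $u,v,w$ has length at least $|x|/3$, and its factor is at most
$C|x|^{-2}$. If it is $w$, the sum over $u,v$ is at most $CR^{-1/2}$. If it is
$u$, then $\nu(v)+\nu(w)\ge0.4\,\nu(x)$, so the sum over $v,w$ is at most
$C|x|^{-1/2}$. The case of $v$ is symmetric.

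Apply~\eqref{eq:conv} at $x'$, with $R$ a large constant, and compare
with~\eqref{eq:step1}. We find a constant $R'$ such that, for all large $x$,
\begin{equation}\label{eq:step3}
 \max_{|w|\le R'}\kappa(x+w)\ge c\,\g(x).
\end{equation}

\noindent\textbf{Step 4: moving the endpoint.}
Fix $w$ with $|w|\le R'$. Let $\Lambda$ be a square of bounded size centred at
$x$, with $x+w$ in its interior. Let $\mathcal F$ be generated by the edges
with no endpoint in $\Lambda$. These edges induce a partition $\psi$ of the
outer neighbours of $\Lambda$ together with a symbol $\infty$. For
$z\in\{x,x+w\}$, the conditional probability
$\pi_z:=\phi^1(z\in\calI\mid\mathcal F)$ is an increasing function of $\psi$.

Merging two classes of $\psi$ amounts to adding an auxiliary open edge $e$.
Consider the finite graph formed by $e$ and the edges touching $\Lambda$, with
the classes of $\psi$ contracted. If $e$ lies on a self-avoiding path from $z$
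to $\infty$, then $\pi_z$ increases strictly: the configuration in which only
this path is open connects $z$ to $\infty$ after the merger but not before.
Otherwise $\pi_z$ does not change, because an FK measure is a product over
two-connected blocks.

Both $x$ and $x+w$ lie in the block containing $\Lambda$, and neither is a cut
vertex. So the same alternative holds for both. There are finitely many
partitions, and hence $C\pi_x-\pi_{x+w}$ is increasing for some $C$. The
variable $\pi_0:=\phi^1(0\in\calI\mid\mathcal F)$ is also increasing, so FKG
gives
\[
 \Cov(\pi_0,\pi_{x+w})\le C\Cov(\pi_0,\pi_x)\le C\kappa(x).
\]
Finally, $\kappa(x+w)-\Cov(\pi_0,\pi_{x+w})$ is at most the probability that
the edges touching $\Lambda$ are jointly pivotal for $\{0\in\calI\}$. By
finite energy, this is at most $C$ times the probability that $0$ lies in a
finite cluster containing a neighbour $z$ of $\Lambda$. In that case
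$N_{0z}\ge2$, which has probability $o(\g(x))$ by Lemma~\ref{lem:loops}. Thus
\[
 \kappa(x+w)\le C\kappa(x)+o(\g(x)).
\]
Together with~\eqref{eq:step3}, this gives $\kappa(x)\ge c\g(x)$ for large
$x$. The proof of Theorem~\ref{thm:fk}, and so of Theorem~\ref{thm:potts}, is
complete. \qed

\appendix
\section{Random walks above a moving boundary}

Estimates of this kind are classical; see~\cite{PP95}. We include a proof
because we need them uniformly in the step law. Let $(D_k)$ start at $0$ and
have independent, identically distributed, centred steps $\Delta_k$. The
constants below depend only on $\alpha$, on a lower bound for the variance of
the steps, and on an exponential tail bound.

\begin{lemma}\label{lem:app}
Let $0<\alpha<1/2$ and $m\ge1$.
\begin{enumerate}
\item[(i)] For $r\ge1$ and $A\ge0$,
\[
 \PP(D_k\ge-r-Ak^\alpha\text{ for all }k\le m)\le C_A\,r\,m^{-1/2}.
\]
\item[(ii)] There is $r$ such that $T:=\min\{k:D_k<k^\alpha-r\}$ satisfies
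$\PP(T>m)\asymp m^{-1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $b(k):=r+Ak^\alpha$, let $T$ be the first time that $D_k<-b(k)$, and
put $P_k:=\PP(T>k)$. By optional stopping,
\[
 \E[D_m+b(m);T>m]\le\E[b(T\wedge m)]+\E[|\Delta_T|;T\le m].
\]
By Harris' inequality, the left side is at least
$P_m\E[D_m^+]\ge c\sqrt m\,P_m$. The last term is at most
\[
 \E[(T\wedge m)^\alpha]+\sum_k\E\big[|\Delta_k|;|\Delta_k|>k^\alpha\big],
\]
and this series converges. Also
$\E[(T\wedge m)^\alpha]\le\sum_{k<m}(k+1)^{\alpha-1}P_k$. So
$u_k:=\sqrt{k+1}\,P_k$ satisfies
\[
 u_m\le Cr+C_A\sum_{k<m}(k+1)^{\alpha-3/2}u_k .
\]
The coefficients are summable, and Gronwall's lemma gives $u_m\le C_Ar$.

(ii) By (i), $\PP(T>k)\le\min(1,Crk^{-1/2})$. This is the upper bound. It also
gives $\E[T\wedge m]\le Cr\sqrt m$, and
$\E[T^\alpha]\le Cr^{2\alpha}\le r/2$ for $r$ large. Since $D_T+r<T^\alpha$,
optional stopping yields
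\[
 \E[D_m+r;T>m]\ge r/2,\qquad
 \E[(D_m+r)^2;T>m]\le r^2+Cr\sqrt m .
\]
The lower bound follows by Cauchy--Schwarz.
\end{proof}

\end{document}
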